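\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{microtype}
\usepackage{mathtools}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\real}{Re}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\title{Uniqueness for ALF Gravitational Instantons\\ with Periodic Spin Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}\noindent
We study ALF gravitational instantons asymptotic to a circle bundle over $\mathbb{R}^3$, without assuming a symmetry, a complex structure, or closeness to a known metric. We prove that if the manifold has a spin structure which is periodic along the circles at infinity, then it is the flat product $\mathbb{R}^3\times S^1$ or a multi-Taub--NUT space. In particular, every spin instanton of odd NUT charge is hyperk\"ahler. The Schwarzschild and Taub-bolt instantons show that neither periodicity nor the spin condition can be dropped. The proof rests on a pointwise identity for two harmonic spinors of opposite chirality, which turns the difference between the ADM and Komar masses into an integral of non-negative terms. The result extends to non-negative Ricci curvature and has an analog in all higher dimensions.
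\end{abstract}

\section{Introduction}
By a gravitational instanton we mean a Ricci-flat Riemannian four-manifold which is complete and non-compact, and whose curvature decays at least quadratically. A central problem is to classify the instantons with a given structure at infinity, see \cite{LiSunSurvey}. In this paper we consider ends which approach a circle bundle over $\mathbb{R}^3$ with fibers of constant length. We call such ends \emph{ALF},\footnote{These ends are also known as ALF-$A_k$, and they include the end of $\mathbb{R}^3\times S^1$. The term ALF is often used more broadly, allowing dihedral ends and ends twisted by a rotation, such as those of the rotating Kerr metrics. The precise definition used here is given in Section \ref{sec:ALF}.} and we call the Euler number of the bundle the \emph{NUT charge}. The classical instantons with these ends are the flat product $\mathbb{R}^3\times S^1$ and the multi-Taub--NUT spaces \cite{Hawking}, which are hyperk\"ahler, and the Riemannian Schwarzschild and Taub-bolt metrics, which have holonomy $\mathit{SO}(4)$.

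Near the Hermitian non-K\"ahler instantons, the problem is well understood. Mode stability of the Kerr and Taub-bolt families was proved by Nilsson \cite{Nilsson}, rigidity by Biquard, Gauduchon and LeBrun \cite{BGL}, and infinitesimal rigidity by Andersson and Araneda \cite{AnderssonAraneda}. One motivation for these results was the conjecture of \cite{AADNS} that all instantons which are ALF in the broad sense are Hermitian. Li and Sun \cite{LiSun} disproved it with examples of arbitrarily large second Betti number, which have twisted ends and are not spin. This leaves the question of when the Einstein equations alone force special geometry.

Global uniqueness theorems are known under several kinds of assumptions. Instantons with a circle symmetry are treated in \cite{MarsSimon,AADNS}, hyperk\"ahler instantons in \cite{MinerbeRigidity,ChenChen}, and Hermitian instantons in \cite{Li}. Ozuch \cite{Ozuch} showed that a linearly stable ALF instanton with a bounded Killing field is locally hyperk\"ahler. Without a symmetry or a complex structure, multi-Taub--NUT metrics can be recognized when the Euler characteristic and signature give equality in the Hitchin--Thorpe inequality \cite{DaiWei,ChenLi}. Furthermore, Li and Zhang \cite{LiZhang} showed that a complete Ricci-flat four-manifold with the homology of $\mathbb{R}^4$ is flat or Taub--NUT.

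Our main theorem requires no additional geometric structure and places no restriction on the Betti numbers. We call a spin structure \emph{periodic} if it admits spinors which are constant in the natural frame at infinity. This is the supersymmetric boundary condition of Kaluza--Klein theory.

\begin{thm}\label{thm:main}
An ALF gravitational instanton with a periodic spin structure is hyperk\"ahler for one of its orientations. It is isometric to a flat product $\mathbb{R}^3\times S^1$ or to a multi-Taub--NUT space.
\end{thm}

Any positive rate of decay to the model end is allowed. The Taub-bolt instanton is not spin, and the Schwarzschild instanton is spin but not periodic, so both parts of the hypothesis are needed. For odd NUT charge, periodicity is automatic.

\begin{cor}\label{cor:odd}
Every spin ALF gravitational instanton of odd NUT charge is a multi-Taub--NUT space. In particular, Taub--NUT is the only ALF gravitational instanton on the complement of a point in a closed spin four-manifold.
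\end{cor}

For example, no punctured connected sum of copies of $S^2\times S^2$ carries an ALF instanton, although these manifolds satisfy the Hitchin--Thorpe inequality strictly. Theorem \ref{thm:main} also shows that the limiting asymptotics of the Kerr family are not attained by any Ricci-flat metric on $\mathbb{R}^2\times S^2$, see Corollary \ref{cor:kerr}. Under the usual decay assumptions of the positive mass theorem, only a sign of the Ricci curvature is needed.

\begin{thm}\label{thm:nonnegative}
The conclusion of Theorem \ref{thm:main} holds for every ALF four-manifold of order $\tau>\frac12$ which has a periodic spin structure, non-negative Ricci curvature and integrable scalar curvature.
\end{thm}

The version in higher dimensions is Theorem \ref{thm:higher}.

Theorem \ref{thm:main} is the ALF counterpart of a theorem of Nakajima \cite{Nakajima}, by which a Ricci-flat asymptotically locally Euclidean spin four-manifold with asymptotically constant spinors is hyperk\"ahler. In that setting the mass vanishes because of the fast decay of the metric, and Witten's argument \cite{Witten} produces a parallel spinor. Witten's argument has been adapted to ALF manifolds \cite{MinerbeMass,KimOzuch}, but it produces a parallel spinor only if the mass is known to have its smallest possible value. This cannot be read off from the end, since the general Taub--NUT family contains Ricci-flat ends of arbitrary mass and NUT charge.

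Our proof bounds Witten's integrand from below instead. Let $\psi$ and $\chi$ be harmonic spinors of opposite chirality and of unit length at infinity, chosen so that their bilinear vector field $Y$ approaches the generator of the circles. Let $A$ be the skew-symmetric part of $\nabla Y$. With suitable normalizations of the masses, the argument amounts to the chain
\begin{equation}\label{eq:chain}
m_{\mathrm{ADM}}=\int\left(|\nabla\psi|^2+|\nabla\chi|^2\right)\geq\int\left(|\chi|^2|\nabla\psi|^2+|\psi|^2|\nabla\chi|^2\right)\geq\int|A|^2\geq m_{\mathrm{Komar}}.
\end{equation}
The first inequality is the maximum principle, the second is an algebraic consequence of the Dirac equation, and the third is Bochner's formula. The two masses agree by the Einstein equations near infinity. For stationary spacetimes this last fact is due to Beig \cite{Beig} and to Ashtekar and Magnon-Ashtekar \cite{Ashtekar}, and we prove a version that needs no Killing field. Equality in \eqref{eq:chain} forces $Y$ to be Killing and one of the spinors to be parallel.

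The method does not apply to twisted or dihedral ends. Nor does it decide whether Schwarzschild and Taub-bolt are the only ALF instantons without a periodic spin structure.

\section{The Quaternionic Spinor Formalism}\label{sec:spinors}
Let $(M,g)$ be a Riemannian spin four-manifold. We write $q_0=1,q_1,q_2,q_3$ for the standard basis of the quaternions $\mathbb{H}$, which carry the real inner product $\langle x,y\rangle=\real(\overline{x}y)$. We shall use the identities
\begin{equation}\label{eq:quaternions}
\sum_{\mu=0}^3\overline{q}_\mu xq_\mu=\sum_{\mu=0}^3q_\mu x\overline{q}_\mu=4\real x,\qquad\sum_{\mu=0}^3\langle xq_\mu,y\rangle^2=|x|^2|y|^2.
\end{equation}
The half-spinor bundles $S_+,S_-$ and the tangent bundle are associated to three representations of $\mathit{Spin}(4)=\mathit{Sp}(1)\times\mathit{Sp}(1)$ on $\mathbb{H}$, in which $(p_+,p_-)$ acts by
\begin{equation}
\psi\mapsto p_+\psi,\qquad\chi\mapsto p_-\chi,\qquad v\mapsto p_-v\overline{p}_+,
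\end{equation}
respectively. Clifford multiplication is given by
\begin{equation}
v\cdot\psi=v\psi\in S_-,\qquad v\cdot\chi=-\overline{v}\chi\in S_+.
\end{equation}
It is skew-adjoint and has square $-|v|^2$. Right multiplication by a constant quaternion is a parallel endomorphism of $S_\pm$ which commutes with Clifford multiplication. We denote the Dirac operator by $D$, and we identify vector fields with one-forms. The norm of a two-tensor is given by $|B|^2=\sum_{a,b}B_{ab}^2$ in an orthonormal frame, and $\Delta=\Div\nabla$ on functions.

\subsection{The Bilinear Identity}
Sections $\psi$ of $S_+$ and $\chi$ of $S_-$ define four vector fields $Y_0,\dots,Y_3$ by
\begin{equation}\label{eq:bilinears}
\langle Y_\mu,v\rangle=\langle v\cdot\psi q_\mu,\chi\rangle.
\end{equation}
Each has length $|\psi||\chi|$. We write $\nabla Y_\mu=B_\mu+A_\mu$, where $B_\mu$ is symmetric and $A_\mu$ is skew-symmetric. The following theorem is the algebraic core of the paper. It holds for every metric.

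\begin{thm}\label{thm:identity}
If $D\psi=0$ and $D\chi=0$, then $\Div Y_\mu=0$ for each $\mu$, and
\begin{equation}\label{eq:identity}
\sum_{\mu=0}^3|A_\mu|^2=|\chi|^2|\nabla\psi|^2+|\psi|^2|\nabla\chi|^2.
\end{equation}
\end{thm}
\begin{proof}
Fix a point and a spin frame there, so that the tangent space and both spinor spaces are identified with $\mathbb{H}$. Let $\psi_a$ and $\chi_a$ be the covariant derivatives in the direction $q_a$, and put
\begin{equation}
\alpha_\nu=\sum_aq_aq_\nu\psi_a,\qquad\beta_\nu=\sum_a\overline{q}_a\overline{q}_\nu\chi_a,\qquad\nu=0,1,2,3.
\end{equation}
The Dirac equations say that $\alpha_0=\beta_0=0$. By \eqref{eq:quaternions},
\begin{equation}\label{eq:alpha}
\sum_{\nu=1}^3|\alpha_\nu|^2=\sum_{\nu=0}^3\sum_{a,b}\real\left(\overline{\psi}_a\overline{q}_\nu\overline{q}_aq_bq_\nu\psi_b\right)=4|\nabla\psi|^2,
\qquad\text{and likewise}\qquad\sum_{\nu=1}^3|\beta_\nu|^2=4|\nabla\chi|^2.
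\end{equation}

Regard $\nabla Y_\mu$ as the endomorphism $v\mapsto\nabla_vY_\mu$. Differentiating \eqref{eq:bilinears}, we find that its inner product with a real endomorphism $J$ of $\mathbb{H}$ is
\begin{equation}
\langle\nabla Y_\mu,J\rangle=\sum_a\langle(Jq_a)\psi_aq_\mu,\chi\rangle+\sum_a\langle(Jq_a)\psi q_\mu,\chi_a\rangle.
\end{equation}
Taking for $J$ the right multiplication $R_\nu$ and the left multiplication $L_\nu$ by $q_\nu$, we get
\begin{align}
\langle\nabla Y_\mu,R_\nu\rangle&=\langle\alpha_\nu q_\mu,\chi\rangle+\langle q_\nu\psi q_\mu,\beta_0\rangle=\langle\alpha_\nu q_\mu,\chi\rangle,\\
\langle\nabla Y_\mu,L_\nu\rangle&=\langle q_\nu\alpha_0q_\mu,\chi\rangle+\langle\psi q_\mu,\beta_\nu\rangle=\langle\psi q_\mu,\beta_\nu\rangle.
\end{align}
The case $\nu=0$ gives $\Div Y_\mu=0$. The six maps $R_\nu,L_\nu$ with $\nu=1,2,3$ form an orthogonal basis of the skew-symmetric endomorphisms, and each has squared norm $4$. Therefore,
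\begin{equation}
|A_\mu|^2=\frac14\sum_{\nu=1}^3\left(\langle\alpha_\nu q_\mu,\chi\rangle^2+\langle\psi q_\mu,\beta_\nu\rangle^2\right).
\end{equation}
Summing over $\mu$ with the last identity in \eqref{eq:quaternions}, and then applying \eqref{eq:alpha}, we obtain \eqref{eq:identity}.
\end{proof}

\section{ALF Four-Manifolds}\label{sec:ALF}
Let $\Sigma\to S^2$ be a principal circle bundle with Euler number $k\in\mathbb{Z}$. Let $T$ be a generator of the circle action, with arbitrary period, and let $\vartheta$ be an invariant one-form on $\Sigma$ with $\vartheta(T)=1$. On $[r_0,\infty)\times\Sigma$ we consider the model metric
\begin{equation}
h=dr^2+r^2g_{S^2}+\vartheta^2.
\end{equation}
A connected, complete Riemannian four-manifold $(M,g)$ is said to be \emph{ALF}, of order $\tau\in(0,1]$ and NUT charge $k$, if the complement of a relatively compact open set is identified with such a model in a way that
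\begin{equation}\label{eq:decay}
|(\nabla^h)^j(g-h)|_h=O(r^{-\tau-j})\qquad\text{for all }j\geq0.
\end{equation}
We extend $r$ to a smooth positive function on $M$.

The end fibers over the exterior of a ball in $\mathbb{R}^3$, with Cartesian coordinates $x_1,x_2,x_3$ and $r=|x|$. Let $e_0=T$, and let $e_i$ be the lift of $\partial/\partial x_i$ to $\ker\vartheta$. The frame $(e_0,e_1,e_2,e_3)$ is orthonormal for $h$. Its only non-zero brackets are $[e_i,e_j]=-d\vartheta(e_i,e_j)e_0$, whose coefficients are homogeneous of degree $-2$ in $x$. It follows that, with respect to $g$,
\begin{equation}\label{eq:basic}
\begin{gathered}
|\nabla^je_a|=O(r^{-\tau-j})\quad(j\geq1),\qquad|\Rm|=O(r^{-2-\tau}),\\
|\nabla r|=1+O(r^{-\tau}),\qquad\Delta r=\frac2r+O(r^{-1-\tau}).
\end{gathered}
\end{equation}

Let $\tilde{E}$ be the $g$-orthonormal frame obtained from $(e_a)$ by the Gram--Schmidt process. A \emph{periodic spin structure} on $M$ consists of an orientation for which $\tilde{E}$ is positive, and a spin structure in which $\tilde{E}$ lifts to a spin frame over the end. Any orthonormal frame $E$ with $|E_a-e_a|\to0$ is homotopic to $\tilde{E}$ near infinity, and therefore lifts there as well. The obstruction to lifting $\tilde{E}$ in a given spin structure lies in $H^1(\Sigma;\mathbb{Z}_2)$. This group vanishes for odd $k$. For even $k$ it equals $\mathbb{Z}_2$, and the obstruction is detected on a single fiber.

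The multi-Taub--NUT metrics have the form $V\,dx^2+V^{-1}\hat{\vartheta}^2$, where $V=1+c\sum_{j=1}^{|k|}|x-p_j|^{-1}$ and $d\hat{\vartheta}=\pm{*}dV$. Their natural orthonormal frame is a section of the $\mathit{Sp}(1)$-structure given by the hyperk\"ahler triple, so the spin structure induced by this triple is periodic. The same holds for $\mathbb{R}^3\times S^1$. Thus all the spaces in the conclusion of Theorem \ref{thm:main} satisfy its hypothesis.

\subsection{Harmonic Spinors and the Mass Identity}
Throughout this subsection, $(M,g)$ satisfies the hypotheses of Theorem \ref{thm:main} or of Theorem \ref{thm:nonnegative}. In either case, $\Ric$ is non-negative and integrable. We fix a smooth function $\zeta\colon\mathbb{R}\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and we put $\zeta_R=\zeta(r/R)$.

The analysis is contained in four lemmas. The first provides a good frame at infinity, using the method of Bando, Kasue and Nakajima \cite{BKN} to improve the curvature decay.

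\begin{lem}\label{lem:frame}
There are a number $\sigma>\max\{\frac12,1-\tau\}$ and a smooth orthonormal frame $E$ near infinity such that
\begin{equation}\label{eq:frame}
|E_a-e_a|=O(r^{-\tau}),\qquad|\nabla E_a|=O(r^{-1-\sigma}).
\end{equation}
\end{lem}
\begin{proof}
If $\tau>\frac12$, we take $E=\tilde{E}$ and $\sigma=\tau$. We may therefore assume that $g$ is Ricci-flat. Fix $\sigma$ with $\max\{\frac12,1-\tau\}<\sigma<1$.

We first show that $|\Rm|=O(r^{-2-\sigma})$. Let $W$ be either half of the Weyl tensor. It satisfies $|\nabla^*\nabla W|\leq C|W|^2$ and, where $W\neq0$, the refined Kato inequality $|\nabla|W||^2\leq\frac35|\nabla W|^2$, see \cite{GurskyLeBrun}. Together with \eqref{eq:basic}, this shows that $u=|W|^{1/3}$ satisfies $u=O(r^{-2/3})$ and
\begin{equation}\label{eq:subsolution}
\Delta u\geq-C_1r^{-2-\tau}u\qquad\text{where }u>0.
\end{equation}
For $0<p<1$, we have $\Delta r^{-p}=(-p(1-p)+O(r^{-\tau}))r^{-p-2}$. Take $p=(2+\sigma)/3$. There is then a radius $r_1$ such that, for all $K,\varepsilon>0$, the function $b=Kr^{-p}+\varepsilon r^{-1/2}$ satisfies
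\begin{equation}\label{eq:supersolution}
\Delta b<-C_1r^{-2-\tau}b\qquad\text{for }r\geq r_1.
\end{equation}
Choose $K$ so that $u\leq Kr^{-p}$ on $\{r=r_1\}$. The quotient $u/b$ tends to zero at infinity. At a positive interior maximum it would satisfy $\Delta u/u\leq\Delta b/b$, contradicting \eqref{eq:subsolution} and \eqref{eq:supersolution}. Hence $u\leq b$, and letting $\varepsilon\to0$ gives $|W|=O(r^{-2-\sigma})$.

Now let $\tilde{\omega}$ be the matrix of connection forms of $\tilde{E}$. Every vector field $Z$ on $\Sigma$ has $g$-length $O(r)$ on the end and commutes with $\partial_r$. By \eqref{eq:decay} and \eqref{eq:basic}, the function $\tilde{\omega}(\partial_r)$ and all its iterated derivatives along such fields are $O(r^{-1-\tau})$, which is integrable in $r$. Consequently, the equation
\begin{equation}
\partial_rG=-\tilde{\omega}(\partial_r)G,\qquad\lim_{r\to\infty}G=I,
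\end{equation}
has a smooth solution with values in $\mathit{SO}(4)$, and $G-I$ and $ZG$ are $O(r^{-\tau})$. The frame $E=\tilde{E}G$ satisfies the first estimate in \eqref{eq:frame}. Its connection form $\omega=G^{-1}\tilde{\omega}G+G^{-1}dG$ satisfies $\omega(\partial_r)=0$, and $\omega(Z)\to0$ as $r\to\infty$. In this frame, $\partial_r(\omega(Z))$ is the matrix of $\Rm(\partial_r,Z)$, so that
\begin{equation}
|\omega(Z)|\leq C\int_r^\infty\rho^{-2-\sigma}|Z|\,d\rho.
\end{equation}
For $Z=T$, the right-hand side is $O(r^{-1-\sigma})$. For $Z\in\ker\vartheta$, the length $|Z|_h$ is proportional to the radius, and the right-hand side is $O(r^{-1-\sigma}|Z|)$. This proves the second estimate.
\end{proof}

Lift $E$ to a spin frame, which identifies $E_a$ with $q_a$. We fix smooth sections $\psi^\circ$ of $S_+$ and $\chi^\circ$ of $S_-$ on $M$ which equal $1\in\mathbb{H}$ in this frame near infinity. We denote by $Y^\circ$ the vector field $Y_0$ formed from them by \eqref{eq:bilinears}, so that $Y^\circ=E_0$ near infinity. Since $\sigma>\frac12$ and the volume growth is cubic, these three fields have square-integrable derivatives.

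For spinors or vector fields, let $\mathcal{H}$ denote the Hilbert space of sections $u$ with $\nabla u\in L^2$ and $u/r\in L^2$. For $u\in\mathcal{H}$ we have $\zeta_Ru\to u$ in $\mathcal{H}$, so that smooth sections of compact support are dense. The existence statement in the next lemma is the standard step of Witten's argument, cf.\ \cite{ParkerTaubes,MinerbeMass}.

\begin{lem}\label{lem:spinors}
There are smooth sections $\psi$ of $S_+$ and $\chi$ of $S_-$ with $D\psi=0$, $D\chi=0$ and $\psi-\psi^\circ,\chi-\chi^\circ\in\mathcal{H}$. They satisfy $|\psi|\leq1$ and $|\chi|\leq1$. If either of them has length $1$ at some point, then it is parallel.
\end{lem}
\begin{proof}
Choose $r_1$ so that $\Div(r^{-1}\nabla r)\geq\frac12r^{-2}$ and $|\nabla r|\leq2$ for $r\geq r_1$. For $u$ of compact support in $M$, the integral of $\Div(|u|^2r^{-1}\nabla r)$ over $\{r\geq r_1\}$ is non-positive. By the Cauchy--Schwarz inequality, this gives $\int_{r\geq r_1}r^{-2}|u|^2\leq64\int_M|\nabla u|^2$. Combining this with the Poincar\'e inequality for $|u|$ on $\{r\leq2r_1\}$, and then using the Lichnerowicz formula \eqref{eq:lichnerowicz} and $\scal\geq0$, we get
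\begin{equation}
\int_Mr^{-2}|u|^2\leq C\int_M|\nabla u|^2\leq C\int_M|Du|^2.
\end{equation}
Thus $\|Du\|_{L^2}$ is an equivalent norm on $\mathcal{H}$, and there is a section $u\in\mathcal{H}$ of $S_+$ which minimizes $\|D(\psi^\circ+u)\|_{L^2}$. Put $\psi=\psi^\circ+u$. The spinor $\varphi=D\psi$ lies in $L^2$ and satisfies $D\varphi=0$ weakly, so it is smooth. Since
\begin{equation}
\int_M|\nabla(\zeta_R\varphi)|^2\leq\int_M|D(\zeta_R\varphi)|^2=\int_M|\nabla\zeta_R|^2|\varphi|^2\to0,
\end{equation}
it is parallel, and it vanishes because $M$ has infinite volume. Hence $\psi$ is harmonic and smooth.

The Lichnerowicz formula now gives
\begin{equation}\label{eq:subharmonic}
\Delta|\psi|^2=2|\nabla\psi|^2+\tfrac12\scal|\psi|^2,
\end{equation}
and by Kato's inequality, $|\psi|$ is subharmonic where it is positive. The function $w=\max\{|\psi|-1,0\}$ is therefore weakly subharmonic. Near infinity we have $w\leq|u|$, so that $w/r\in L^2$. Caccioppoli's inequality yields
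\begin{equation}
\int_M\zeta_R^2|\nabla w|^2\leq4\int_M|\nabla\zeta_R|^2w^2\to0.
\end{equation}
Thus $w$ is constant, and $w=0$ because $1/r\notin L^2$. This proves $|\psi|\leq1$. If equality holds somewhere, then it holds everywhere by the strong maximum principle, and \eqref{eq:subharmonic} shows that $\nabla\psi=0$. The same argument applies to $\chi$.
\end{proof}

For a bounded spinor $\varphi$ and a bounded vector field $Y$ with square-integrable derivatives, we define the absolutely convergent integrals
\begin{align}
\mathcal{W}(\varphi)&=\int_M\left(|\nabla\varphi|^2-|D\varphi|^2+\tfrac14\scal|\varphi|^2\right),\\
\mathcal{B}(Y)&=\int_M\left(\nabla_aY_b\nabla^bY^a-(\Div Y)^2+\Ric(Y,Y)\right).
\end{align}
In \eqref{eq:chain}, the ADM mass stands for $\mathcal{W}(\psi^\circ)+\mathcal{W}(\chi^\circ)$, and the Komar mass stands for $-\mathcal{B}(Y^\circ)$.

\begin{lem}\label{lem:invariance}
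Let $\psi,\chi$ be as in Lemma \ref{lem:spinors}, and define $Y_0$ by \eqref{eq:bilinears}. Then $\mathcal{W}(\psi)=\mathcal{W}(\psi^\circ)$, $\mathcal{W}(\chi)=\mathcal{W}(\chi^\circ)$ and $\mathcal{B}(Y_0)=\mathcal{B}(Y^\circ)$.
\end{lem}
\begin{proof}
Since $\psi$ and $\chi$ are bounded, $Y_0$ is bounded and $\nabla Y_0\in L^2$. Furthermore, $Z=Y_0-Y^\circ$ satisfies $|Z|\leq C(|\psi-\psi^\circ|+|\chi-\chi^\circ|)$, so that $Z\in\mathcal{H}$. Write $\mathcal{B}(\cdot,\cdot)$ for the symmetric bilinear form associated to $\mathcal{B}$. By the polarized version of \eqref{eq:bochner}, it vanishes if one argument has compact support. Hence
\begin{equation}
\mathcal{B}(Y_0)-\mathcal{B}(Y^\circ)=\mathcal{B}(Y_0+Y^\circ,Z)=\lim_{R\to\infty}\mathcal{B}(Y_0+Y^\circ,\zeta_RZ)=0.
\end{equation}
Here, the derivative terms converge because $\nabla(\zeta_RZ)\to\nabla Z$ in $L^2$, and the curvature term converges because $\Ric\in L^1$. The statements about $\mathcal{W}$ follow in the same way from \eqref{eq:lichnerowicz}.
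\end{proof}

The last lemma is the equality of the two masses. Its proof is modeled on the expression of the ADM mass in terms of the Ricci tensor, for which see \cite{Herzlich}.

\begin{lem}\label{lem:mass}
We have $\mathcal{W}(\psi^\circ)+\mathcal{W}(\chi^\circ)+\mathcal{B}(Y^\circ)=0$.
\end{lem}
\begin{proof}
Write $\omega_{abc}=\langle\nabla_{E_a}E_b,E_c\rangle=O(r^{-1-\sigma})$. Repeated indices are summed, with $a,b,c$ running over $0,\dots,3$ and $i,j,l$ over $1,2,3$. Let $\mathcal{I}$ denote the sum in the statement. By Appendix \ref{sec:bochner}, its integrand is the divergence of
\begin{equation}
X=U(\psi^\circ)+U(\chi^\circ)+\nabla_{Y^\circ}Y^\circ-(\Div Y^\circ)Y^\circ.
\end{equation}
The volume element acts on $S_+$ and $S_-$ with opposite signs, so the last term of \eqref{eq:witten_frame} cancels between $\psi^\circ$ and $\chi^\circ$. Near infinity, we therefore have $|X|=O(r^{-1-\sigma})$ and
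\begin{equation}\label{eq:X}
X_j=\langle X,E_j\rangle=\omega_{llj}+2\omega_{00j}.
\end{equation}

For large $R$, define functions of $x\in\mathbb{R}^3$ by
\begin{equation}\label{eq:H}
\begin{gathered}
f=\tfrac12r^2\zeta_R,\qquad\eta=\Delta_0f-2\zeta_R,\\
H_{ij}=\partial_i\partial_jf-\zeta_R\delta_{ij},\qquad H_{00}=\eta-\zeta_R,\qquad H_{0i}=H_{i0}=0,
\end{gathered}
\end{equation}
where $\Delta_0$ is the Euclidean Laplacian. Then $\eta=1$ for $r\leq R$ and $\eta=0$ for $r\geq2R$, while $H_{ab}$ is supported in $\{R\leq r\leq2R\}$. We may thus regard $\eta$ and $H_{ab}$ as smooth functions on $M$. They are bounded independently of $R$, and their first derivatives are $O(R^{-1})$. With the convention $\partial_0=0$, the first estimate in \eqref{eq:frame} shows that $E_c$ acts on them as $\partial_c$, up to an error $O(R^{-1-\tau})$. The region $\{R\leq r\leq2R\}$ has volume $O(R^3)$, and $\sigma+\tau>1$. By dominated convergence and integration by parts, we get
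\begin{equation}\label{eq:flux}
\mathcal{I}=\lim_{R\to\infty}\int_M\eta\Div X=-\lim_{R\to\infty}\int_MX_j\partial_j\eta.
\end{equation}

On the other hand, multiply the expression \eqref{eq:ricci_frame} for the Ricci tensor by $H_{ab}$ and integrate by parts. Since $\Div E_c=O(r^{-1-\sigma})$, we obtain
\begin{equation}\label{eq:ricci_pairing}
\int_MH_{ab}\Ric(E_a,E_b)=\int_M\left(-\partial_cH_{ab}\,\omega_{abc}+\partial_aH_{ab}\,\omega_{cbc}\right)+O(R^{1-\sigma-\tau})+O(R^{1-2\sigma}).
\end{equation}
As $\omega_{abc}$ is skew in its last two indices, we have $\partial_l\partial_i\partial_jf\,\omega_{ijl}=0$ and $\omega_{cjc}=-\omega_{llj}-\omega_{00j}$. The integrand on the right of \eqref{eq:ricci_pairing} is therefore
\begin{multline}\label{eq:integrand}
\partial_j\zeta_R\,\omega_{llj}-\partial_jH_{00}\,\omega_{00j}-\partial_j(\Delta_0f-\zeta_R)(\omega_{llj}+\omega_{00j})\\
=-\partial_j(\Delta_0f-2\zeta_R)(\omega_{llj}+\omega_{00j})-\partial_j\eta\,\omega_{00j},
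\end{multline}
which equals $-X_j\partial_j\eta$ by \eqref{eq:X}. The error terms in \eqref{eq:ricci_pairing} tend to zero as $R\to\infty$, and so does the left-hand side, because $\Ric\in L^1$. By \eqref{eq:flux}, we conclude that $\mathcal{I}=0$.
\end{proof}

\subsection{Uniqueness}
We now combine these lemmas with the bilinear identity. In the last step we use the following theorem of Minerbe \cite{MinerbeRigidity}, see also \cite{ChenChen}: a complete hyperk\"ahler four-manifold with faster than quadratic curvature decay, which is asymptotic to a circle fibration over $\mathbb{R}^3$ with fibers of constant length, is $\mathbb{R}^3\times S^1$ or a multi-Taub--NUT space.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:nonnegative}]
Let $\psi$ and $\chi$ be the harmonic spinors of Lemma \ref{lem:spinors}. By Theorem \ref{thm:identity}, we have $\Div Y_0=0$. Since $\nabla_a(Y_0)_b\nabla^b(Y_0)^a=|B_0|^2-|A_0|^2$, Lemmas \ref{lem:invariance} and \ref{lem:mass} give
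\begin{equation}
0=\int_M\left(|\nabla\psi|^2+|\nabla\chi|^2+|B_0|^2-|A_0|^2+\tfrac14\scal\left(|\psi|^2+|\chi|^2\right)+\Ric(Y_0,Y_0)\right).
\end{equation}
Eliminating $|A_0|^2$ by means of \eqref{eq:identity}, we arrive at
\begin{multline}\label{eq:squares}
0=\int_M\Big((1-|\chi|^2)|\nabla\psi|^2+(1-|\psi|^2)|\nabla\chi|^2+|B_0|^2+|A_1|^2+|A_2|^2+|A_3|^2\\
+\tfrac14\scal\left(|\psi|^2+|\chi|^2\right)+\Ric(Y_0,Y_0)\Big).
\end{multline}
Every term is non-negative by Lemma \ref{lem:spinors}, and so every term vanishes identically.

If $|\chi|=1$ at some point, then $\chi$ is parallel by Lemma \ref{lem:spinors}. Otherwise $|\chi|<1$ everywhere, and the first term of \eqref{eq:squares} shows that $\psi$ is parallel. Neither spinor is identically zero, since $\psi^\circ,\chi^\circ\notin\mathcal{H}$. The stabilizer in $\mathit{Spin}(4)$ of a non-zero half-spinor is one of the factors $\mathit{Sp}(1)$, so $g$ is hyperk\"ahler for one of the orientations. By \eqref{eq:decay} and \eqref{eq:basic}, Minerbe's theorem applies, and this completes the proof.
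\end{proof}

The other terms of \eqref{eq:squares} say that $Y_0$ is a Killing field and that $Y_1,Y_2,Y_3$ are closed. The identity thus produces the circle symmetry of the multi-Taub--NUT metric, together with the differentials of its Cartesian coordinates.

\begin{proof}[Proof of Corollary \ref{cor:odd}]
For odd $k$ we have $H^1(\Sigma;\mathbb{Z}_2)=0$. With the orientation determined by $\tilde{E}$, every spin structure is therefore periodic, and Theorem \ref{thm:main} applies. The flat product is excluded since it has $k=0$. A punctured closed four-manifold is simply connected at infinity, so any ALF end on it has $|k|=1$, and the multi-Taub--NUT space with one center is Taub--NUT.
\end{proof}

We finally turn to the Kerr family. Let $(r,t)$ be polar coordinates on $\mathbb{R}^2$, and let $(\theta,\phi)$ be spherical coordinates on $S^2$. For $\kappa>0$ and $\lambda\in\mathbb{R}$, consider the flat metric
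\begin{equation}
h_{\kappa,\lambda}=dr^2+r^2\left(d\theta^2+\sin^2\theta\,(d\phi-\lambda\,dt)^2\right)+\kappa^{-2}dt^2
\end{equation}
on the end of $\mathbb{R}^2\times S^2$. The Riemannian Kerr metric with mass $m>0$ and rotation parameter $a$ is asymptotic to such a metric with $\lambda=a/\sqrt{m^2+a^2}$, see \cite[Section~3]{Nilsson}. The Kerr family thus realizes all $\lambda\in(-1,1)$.

\begin{cor}\label{cor:kerr}
No complete Ricci-flat metric on $\mathbb{R}^2\times S^2$ is asymptotic, in the sense of \eqref{eq:decay}, to $h_{\kappa,1}$ or $h_{\kappa,-1}$.
\end{cor}
\begin{proof}
For $\lambda\in\mathbb{Z}$, the angle $\phi-\lambda t$ is well defined modulo $2\pi$, and it exhibits $h_{\kappa,\lambda}$ as a model metric with $k=0$. Consider a fiber on the axis $\theta=0$. It bounds a disk in $\mathbb{R}^2\times\{\theta=0\}$, over which we frame the tangent bundle by the Cartesian frame of $\mathbb{R}^2$ and a constant frame of $S^2$. Relative to this framing, the pair $(e_3,e_0)$ turns once along the fiber, and the pair $(e_1,e_2)$ turns $|\lambda|$ times. The resulting loop in $\mathit{SO}(4)$ is contractible exactly when $\lambda$ is odd. Hence the spin structure of $\mathbb{R}^2\times S^2$ is periodic for $\lambda=\pm1$, while it is not periodic in the Schwarzschild case $\lambda=0$. For $\lambda=\pm1$, Theorem \ref{thm:main} would identify $\mathbb{R}^2\times S^2$ with $\mathbb{R}^3\times S^1$, which is impossible.
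\end{proof}

\section{Higher Dimensions}\label{sec:higher}
For $n\geq5$, every circle bundle over $S^{n-2}$ is trivial. We call a connected, complete $n$-manifold ALF of order $\tau>0$ if it satisfies \eqref{eq:decay} outside a compact set, where $h$ is now the flat product metric on the end of $\mathbb{R}^{n-1}\times S^1$. Periodic spin structures are defined as before, using the Gram--Schmidt frame $E$ of the coordinate frame, with $E_0$ tangent to the circle. In these dimensions the relation between the two masses leaves enough room to replace Theorem \ref{thm:identity} by the Cauchy--Schwarz inequality.

\begin{thm}\label{thm:higher}
Let $(M,g)$ be an ALF manifold of dimension $n\geq5$ and order $\tau>\frac{n-3}{2}$, with a periodic spin structure, non-negative Ricci curvature and integrable scalar curvature. Then $(M,g)$ is isometric to a flat product $\mathbb{R}^{n-1}\times S^1$.
\end{thm}
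\begin{proof}
We use the complex spinor bundle, of rank $N$, with the real part of its Hermitian inner product. To a spinor $\varphi$ we associate the vector field $Y(\varphi)$ given by $\langle Y(\varphi),v\rangle=\langle\sqrt{-1}\,v\cdot\varphi,\varphi\rangle$. It satisfies
\begin{equation}\label{eq:current}
|\nabla Y(\varphi)|\leq2|\varphi||\nabla\varphi|,\qquad\Div Y(\varphi)=2\langle\sqrt{-1}\,D\varphi,\varphi\rangle.
\end{equation}
Choose smooth spinors $\psi^\circ_1,\dots,\psi^\circ_N$ which, near infinity, are constant in the frame $E$ and form a unitary basis of eigenvectors of $\sqrt{-1}\,E_0$. Then $Y(\psi^\circ_s)=\pm E_0$ near infinity. The frame satisfies \eqref{eq:frame} with $\sigma=\tau$, and so $\nabla\psi^\circ_s\in L^2$. The proofs of Lemmas \ref{lem:spinors} and \ref{lem:invariance} apply without change. They give harmonic spinors $\psi_s$ with $\psi_s-\psi^\circ_s\in\mathcal{H}$ and $|\psi_s|\leq1$, such that the number
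\begin{equation}
\mathcal{I}=\frac1N\sum_{s=1}^N\big(2(n-3)\mathcal{W}(\psi_s)+\mathcal{B}(Y(\psi_s))\big)
\end{equation}
is unchanged when each $\psi_s$ is replaced by $\psi^\circ_s$.

A product of four distinct frame vectors anticommutes with each of its factors, and hence has trace zero. The last term of \eqref{eq:witten_frame} therefore drops out of the sum over $s$. It follows that $\mathcal{I}=\int_M\Div X$, where $|X|=O(r^{-1-\tau})$ and, near infinity,
\begin{equation}
X_j=(n-3)(\omega_{llj}+\omega_{00j})+\omega_{00j}.
\end{equation}
We now repeat the proof of Lemma \ref{lem:mass} on $\mathbb{R}^{n-1}$, with $\eta=(\Delta_0f-2\zeta_R)/(n-3)$ in \eqref{eq:H}. Again $\eta=1$ for $r\leq R$, the functions $H_{ab}$ are supported in $\{R\leq r\leq2R\}$, and the expression \eqref{eq:integrand} equals $-X_j\partial_j\eta$. The error terms are $O(R^{n-3-2\tau})$, and so $\mathcal{I}=0$.

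By \eqref{eq:current} and the non-negativity of the Ricci curvature, this gives
\begin{equation}
0\geq\sum_{s=1}^N\int_M\left(2(n-3)-4|\psi_s|^2\right)|\nabla\psi_s|^2\geq4\sum_{s=1}^N\int_M\left(1-|\psi_s|^2\right)|\nabla\psi_s|^2.
\end{equation}
Together with the last statement of Lemma \ref{lem:spinors}, this shows that every $\psi_s$ is parallel. These spinors are linearly independent over $\mathbb{C}$, since no non-trivial combination of the $\psi^\circ_s$ lies in $\mathcal{H}$. The holonomy is therefore trivial, and $M$ is the quotient of $\mathbb{R}^n$ by a discrete group of translations. Since the volume growth is of order $r^{n-1}$, this group has rank one.
\end{proof}

\appendix
\section{Bochner Formulas}\label{sec:bochner}
For a spinor $\varphi$, define the vector field $U(\varphi)$ by $\langle U(\varphi),v\rangle=\langle\varphi,\nabla_v\varphi+v\cdot D\varphi\rangle$. The Lichnerowicz formula $D^2=\nabla^*\nabla+\frac14\scal$, see \cite[Chapter~II]{LawsonMichelsohn}, gives
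\begin{equation}\label{eq:lichnerowicz}
\Div U(\varphi)=|\nabla\varphi|^2-|D\varphi|^2+\tfrac14\scal|\varphi|^2.
\end{equation}
For a vector field $Y$, commuting covariant derivatives gives
\begin{equation}\label{eq:bochner}
\Div\left(\nabla_YY-(\Div Y)Y\right)=\nabla_aY_b\nabla^bY^a-(\Div Y)^2+\Ric(Y,Y).
\end{equation}

\section{Connection Coefficients}\label{sec:coefficients}
Let $E$ be an orthonormal frame in any dimension, and let $\omega_{abc}=\langle\nabla_{E_a}E_b,E_c\rangle=-\omega_{acb}$. From the definition of the curvature tensor,
\begin{equation}\label{eq:ricci_frame}
\Ric(E_a,E_b)=\sum_c\left(E_c\omega_{abc}-E_a\omega_{cbc}\right)+O(|\omega|^2).
\end{equation}
Let $\varphi$ be a unit spinor which is constant in a lift of $E$. Then $\nabla_{E_a}\varphi=\frac14\sum_{b,c}\omega_{abc}E_bE_c\cdot\varphi$, which is orthogonal to $\varphi$, so that
\begin{equation}
\langle U(\varphi),E_d\rangle=\frac14\sum_{a,b,c}\omega_{abc}\langle\varphi,E_dE_aE_bE_c\cdot\varphi\rangle.
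\end{equation}
For $b\neq c$, the product $E_dE_aE_bE_c$ equals $1$ if $(a,d)=(b,c)$, and $-1$ if $(a,d)=(c,b)$. In all other cases with a repeated index it is, up to sign, a product of two distinct frame vectors, which is skew-adjoint and does not contribute. Hence
\begin{equation}\label{eq:witten_frame}
\langle U(\varphi),E_d\rangle=\frac12\sum_a\omega_{aad}+\frac14\sum_{\substack{a,b,c\\a,b,c,d\text{ distinct}}}\omega_{abc}\langle\varphi,E_dE_aE_bE_c\cdot\varphi\rangle.
\end{equation}

\end{document}
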